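\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem~\ref{thm:main}}
\newtheorem*{thmB}{Theorem~\ref{thm:automatic}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\flag}{flag}
\DeclareMathOperator{\Eq}{Eq}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The isomorphism problem for automatic groups]{A combination theorem and the isomorphism problem for automatic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm decides whether two automatic groups are isomorphic, even among groups of geometric dimension two. The examples split over free groups, and their vertex groups are a free group and a product of two free groups. We prove that they are automatic by a combination theorem that allows the edge maps to distort lengths.
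\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a finite symmetric generating set. Then $G$ is \emph{automatic} if there is a regular language mapping onto $G$, and a constant $C$, with the following property: whenever two words of the language represent elements at distance at most $1$, their prefixes of length $i$ represent elements at distance at most $C$, for every $i$. See \cite[Thm~2.3.5]{Epstein}.

Our main result is that the isomorphism problem for automatic groups is unsolvable:

\begin{thmA}
There is an algorithm that takes $n\in\N$ and returns finite presentations of automatic groups $G_n$ and $G_n'$, such that $\{n : G_n\cong G_n'\}$ is not recursive. Each of these groups is the fundamental group of a finite aspherical $2$-complex.
\end{thmA}

An automatic structure can be computed from any finite presentation of an automatic group \cite[Ch~5]{Epstein}, so the problem stays unsolvable when automatic structures are supplied with the input.

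The question goes back to the beginnings of the theory \cite{Epstein}; see also the survey \cite{Rees}. The isomorphism problem is solvable for hyperbolic groups, by work of Sela, Dahmani--Groves and Dahmani--Guirardel \cite{Sela,DahmaniGroves,DahmaniGuirardel}. It was known to be unsolvable in three classes that contain the automatic groups. Baumslag, Gersten, Shapiro and Short treated asynchronously automatic groups \cite{BGSS}, Bridson treated combable groups \cite{Bridson}, and Olshanskii and Sapir treated groups with quadratic Dehn function \cite{OlshanskiiSapir}. Theorem~\ref{thm:main} implies the unsolvability in all three classes.

We control our normal forms only under right multiplication, and the following questions are not settled here:

\begin{prob}
Is the isomorphism problem solvable for biautomatic groups? Is it solvable for CAT(0) groups?
\end{prob}

Let $\alpha,\beta:E\to F$ be monomorphisms between nontrivial finitely generated free groups. All of our examples have the form
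\[
G(\alpha,\beta)=\left\langle\, F,\ E\times E,\ s,\ t \ \left|\
\begin{array}{l}
(x,1)=\alpha(x),\quad s(1,x)s^{-1}=\beta(x),\\
t(x,x)t^{-1}=(x,x)\qquad (x\in E)
\end{array}\right.\right\rangle .
\]
The letter $t$ records the identification of the two factors of $E\times E$ without conjugating one to the other. In this way $G(\alpha,\beta)$ retains information about the equations $\alpha(x)w'=w\beta(x)$, and such equations can simulate a counter machine.

We call the pair $(\alpha,\beta)$ \emph{balanced} if $\alpha$ and $\beta$ induce sufficiently similar metrics on $E$; see Definition~\ref{defn:balanced}. Most of the work lies in proving the following:

\begin{thmB}
If $(\alpha,\beta)$ is balanced, then $G(\alpha,\beta)$ is automatic.
\end{thmB}

As in earlier combination theorems \cite{BGSS,HHRS}, the normal form follows a geodesic in the Bass--Serre tree, and a change at the end of a word is passed back through the edge groups. The difficulty is that this may alter the lengths of arbitrarily many syllables, which destroys synchronous fellow travelling. We retract a product of two trees onto its diagonal by taking midpoints, so that the change decays as it is passed back. We then round it off in the manner of a Gray code, so that no long carry occurs.

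Section~\ref{sec:automatic} contains the proof of Theorem~\ref{thm:automatic}. Section~\ref{sec:machine} produces a balanced pair for which the above equations are undecidable. Section~\ref{sec:linked} explains how to recognize equalizers of $\alpha$ and $\beta$ inside the abstract group $G(\alpha,\beta)$. These are combined in Section~\ref{sec:main} to give Theorem~\ref{thm:main}.

\section{The automatic structure}\label{sec:automatic}

This section is devoted to Theorem~\ref{thm:automatic}. We state it now, and prove it once the normal forms have been constructed. Trees are simplicial, with edges of length $1$, and products of trees carry the supremum metric.

\begin{defn}\label{defn:balanced}
The pair $(\alpha,\beta)$ is \emph{balanced} if $F$ acts freely and cocompactly on a tree $T$ such that:
\begin{enumerate}
\item there are subtrees $T_1,T_2\subseteq T$ on which $E$ acts cocompactly, through $\alpha$ and $\beta$ respectively;
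\item there are $E$-equivariant $L$-Lipschitz maps $T_1\to T_2$ and $T_2\to T_1$, where $1\leq L<\sqrt2$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:automatic}
If $(\alpha,\beta)$ is balanced, then $G(\alpha,\beta)$ is automatic.
\end{thm}

An \emph{$n$-point} of a tree is a point whose distance to the vertices lies in $\frac1n\Z$. An $n$-point of a product is a pair of $n$-points. After increasing $L$ slightly, we may assume that the two maps in Definition~\ref{defn:balanced} send vertices to rational points and are linear on edges. There is then an integer $M$ such that they send $n$-points to $Mn$-points for all $n$.

Let $G=G(\alpha,\beta)$, let $P=E\times E$, and let $\Delta\leqslant P$ be the diagonal. Then $G$ splits as a graph of groups with vertex groups $F$ and $P$. Two edges, of \emph{types} $1$ and $2$, join these vertices and carry the groups $E\times 1$ and $1\times E$. A loop at $P$, of \emph{type} $\Delta$, carries $\Delta$. Let $\mathcal T$ be the Bass--Serre tree, and let $u_0$ be its vertex corresponding to the coset $F$.

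We attach spaces to $\mathcal T$, equivariantly with respect to $G$. Fix vertices $o\in T$ and $o_i\in T_i$. Each $F$-vertex gets a copy of $T$, and the copy at $u_0$ is $T$ itself. Each $P$-vertex gets a copy of $T_1\times T_2$ and also a copy of $T_1\times T_1$. Applying the maps of Definition~\ref{defn:balanced} in the second coordinate gives equivariant $L$-Lipschitz \emph{conversions} between these two products, in both directions.

Each oriented edge $\eps$ of $\mathcal T$ gets a tree $Y_\eps$, which is embedded isometrically in one space at each end of $\eps$. Up to translation the embeddings are as follows:
\begin{itemize}
\item for type $1$, the tree $T_1$ is embedded as $T_1\subseteq T$ and as $T_1\times\{o_2\}\subseteq T_1\times T_2$;
\item for type $2$, the tree $T_2$ is embedded as $T_2\subseteq T$ and as $\{o_1\}\times T_2\subseteq T_1\times T_2$;
\item for type $\Delta$, the tree $T_1$ is embedded as the diagonal of $T_1\times T_1$ at both ends.
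\end{itemize}
Let $Z_\eps$ be the space at the terminal vertex of $\eps$ in which $Y_\eps$ is embedded. We define a retraction $\rho_\eps:Z_\eps\to Y_\eps$. It is the nearest point projection in $T$, and the coordinate projection in $T_1\times T_2$. In $T_1\times T_1$ it sends $(x,x')$ to $(m,m)$, where $m$ is the midpoint of $[x,x']$. Let $\ell_\eps(z)=\dist(z,\rho_\eps z)$. Both $\rho_\eps$ and $\ell_\eps$ are $1$-Lipschitz. The \emph{segment} of $z\in Z_\eps$ is the path of length $\ell_\eps(z)$ from $\rho_\eps z$ to $z$ in which each coordinate is either constant or a unit speed geodesic.

A \emph{turn} is a reduced edge path $\eps\eps'$ in $\mathcal T$. It is \emph{mixed} if exactly one of its edges has type $\Delta$. A turn determines a map $j:Y_{\eps'}\to Z_\eps$, namely the embedding of $Y_{\eps'}$ at the initial vertex of $\eps'$, followed by a conversion if the turn is mixed.

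\begin{lem}\label{lem:turn}
Let $\eps\eps'$ be a turn, and let $\pi=\rho_\eps\circ j$ and $\ell=\ell_\eps\circ j$.
\begin{enumerate}
\item If the turn is not mixed, then for all $y,y'\in Y_{\eps'}$ we have
\[\dist(\pi y,\pi y')+|\ell(y)-\ell(y')|\leq \dist(y,y').\]
Moreover, $j$ and $\pi$ send $n$-points to $n$-points whenever $n$ is even.
\item If the turn is mixed, then $j$, $\pi$ and $\ell$ are $L$-Lipschitz, and $j$ and $\pi$ send $n$-points to $2Mn$-points. If in addition $\eps$ has type $\Delta$, then $\pi$ is $\frac L2$-Lipschitz.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose the turn is not mixed, so that $j$ is an isometric embedding. If $Z_\eps$ is a copy of $T_1\times T_2$, then either $\pi$ is an isometry and $\ell$ is constant, or $\pi$ is constant and $\ell$ is $1$-Lipschitz. In the other two cases we have
\[\dist(z,w)=\ell_\eps(z)+\dist(\rho_\eps z,w)\qquad (z\in Z_\eps,\ w\in Y_\eps).\]
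For the diagonal, this is the identity $\max\{\dist(x,w),\dist(x',w)\}=\frac12\dist(x,x')+\dist(m,w)$, which holds in any tree. Taking $w=\rho_\eps z'$ gives $\ell_\eps(z)+\dist(\rho_\eps z,\rho_\eps z')\leq\dist(z,z')+\ell_\eps(z')$. The inequality follows by symmetry.

The claim about $n$-points in (1) is clear unless both edges have type $\Delta$. In that case translate so that $Y_\eps$ is the diagonal. Then $jy=(x,x')$ where $x$ and $x'$ lie in one $E$-orbit, and so they lie at the same distance $\delta\in\frac1n\Z$ from the vertex set. Thus $\dist(x,x')$ is congruent to $0$ or $\pm2\delta$ modulo $\Z$. As $n$ is even, half of this distance lies in $\frac1n\Z$, and the midpoint is an $n$-point.

The first sentence of (2) follows from the properties of the conversions. If $\eps$ has type $\Delta$ and $\eps'$ does not, then one coordinate of $j$ is constant. The last claim follows, since the midpoint map of a tree is $\frac12$-Lipschitz in each variable.
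\end{proof}

Fix $k\geq1$ with $(L^2/2)^k<\frac12$, and let $N=(2M)^{2k+2}$.

A \emph{flag} is a closed half-edge $\phi$ of one of the trees $Y_\eps$. Its endpoints are a vertex $v(\phi)$ and an edge midpoint $m(\phi)$. Two flags are \emph{adjacent} if they intersect, and flags of $Y_\eps$ that are not adjacent lie at distance at least $\frac12$. Since $G$ acts freely on the points of the trees $Y_\eps$, we can equivariantly choose a flag $\flag(y)$ containing each such point $y$.

Let $\Omega$ consist of all flags, together with the $N$-points of the disjoint union of all the spaces attached to vertices and oriented edges. Then $G$ acts freely on $\Omega$ with finitely many orbits. Choose an equivariant map $\pos:\Omega\to G$ with $\pos(o)=1$, and use it to pull back a word metric. A $G$-invariant set of pairs in $\Omega$ is at bounded distance exactly when it has finitely many orbits. In all sequences considered below, consecutive terms are at uniformly bounded distance.

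Two finite sequences in $\Omega$ are \emph{$C$-close} if their lengths differ by at most $C$, and their $i$-th terms are within $C$ of each other for all $i$. Here the shorter sequence is padded with its last term. A $G$-invariant family of sequences is \emph{regular} if the words spelled by the orbits of consecutive pairs form a regular language. As the action is free, a sequence is determined by its word and its first term.

\begin{defn}
Let $\eps_1\cdots\eps_n$ be a reduced path in $\mathcal T$ with at most $2k$ mixed turns, and let $y_n\in Y_{\eps_n}$. For $i<n$, define $z_i=j(y_{i+1})\in Z_{\eps_i}$ and $y_i=\rho_{\eps_i}(z_i)\in Y_{\eps_i}$. Suppose that these are all $N$-points. The \emph{chain} ending at $y_n$ is the sequence
\[y_1,\ \sigma_1,\ y_2,\ \sigma_2,\ \ldots,\ \sigma_{n-1},\ y_n,\]
where $\sigma_i$ lists the points of the segment of $z_i$ at intervals of $\frac1N$. Given instead $z_n\in Z_{\eps_n}$, the \emph{extended chain} ending at $z_n$ is obtained by setting $y_n=\rho_{\eps_n}(z_n)$ and appending $\sigma_n$. A \emph{stage} is a chain that has exactly $2k$ mixed turns, and whose last turn is mixed.
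\end{defn}

By Lemma~\ref{lem:turn}, the supposition about $N$-points holds whenever the final point is a $2M$-point.

\begin{lem}\label{lem:chains}
For each $R$ there is $C$ such that any two chains, or any two extended chains, over the same edge path are $C$-close provided that their final points are within $R$ of each other in $Y_{\eps_n}$ or $Z_{\eps_n}$.
\end{lem}

\begin{proof}
Use primes for the second chain. Let $\delta_i=\dist(y_i,y_i')$, and let $\ell_i$ and $\ell'_i$ be the lengths of the $i$-th segments. Lemma~\ref{lem:turn} gives $\delta_i\leq L^{2k}R$ for all $i$. At a turn that is not mixed we have $|\ell_i-\ell_i'|\leq\delta_{i+1}-\delta_i$. These bounds telescope along each run of such turns, and there are at most $2k+1$ runs. Each of the at most $2k+1$ remaining differences is bounded by $L^{2k+1}R$. Hence $\sum|\ell_i-\ell_i'|$ is bounded in terms of $R$, and so $\sigma_i$ and $\sigma_i'$ begin at boundedly different times. In each coordinate they follow geodesics of a tree with nearby endpoints, so they stay a bounded distance apart.
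\end{proof}

Let $\eps$ be an edge of $\mathcal T$ pointing away from $u_0$, and consider the reduced path from $u_0$ that ends with $\eps$. We call $\eps$ a \emph{checkpoint} if this path is $\eps$ alone, or if its last turn is mixed and its number of mixed turns is divisible by $2k$. In the second case, let $\eps^-$ be the preceding checkpoint and let $\Pi:Y_\eps\to Y_{\eps^-}$ be the composite of the intervening maps $\pi$. Mixed turns alternately enter and leave the edges of type $\Delta$. Therefore $\Pi$ is $(L^2/2)^k$-Lipschitz by Lemma~\ref{lem:turn}, and so
\begin{equation}\label{eq:adjacent}
\dist(y,y')\leq1\quad\Longrightarrow\quad \flag(\Pi y)\text{ and }\flag(\Pi y')\text{ are adjacent.}
\end{equation}

For each checkpoint $\eps$ and each flag $\phi$ of $Y_\eps$, we define a sequence $\gamma(\phi)$ from $o$ to $\phi$. If $\eps$ starts at $u_0$, then $\gamma(\phi)$ lists the $N$-points of the geodesic in $T$ from $o$ to $v(\phi)$, and then $\phi$. Otherwise we set
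\begin{equation}\label{eq:gamma}
\gamma(\phi)=\gamma(\phi^-),\ p,\ \phi ,\qquad\text{where }\phi^-=\flag\big(\Pi\, m(\phi)\big),
\end{equation}
and $p$ is the stage from $Y_{\eps^-}$ that ends at $v(\phi)$. Note that $p$ depends only on the vertex of $\phi$, whereas $\phi^-$ depends only on its midpoint.

\begin{lem}\label{lem:gray}
There is $C$ such that $\gamma(\phi)$ and $\gamma(\phi')$ are $C$-close whenever $\phi$ and $\phi'$ are adjacent flags at a checkpoint.
\end{lem}

\begin{proof}
Let $\phi_1,\ldots,\phi_n=\phi$ and $\phi'_1,\ldots,\phi'_n=\phi'$ be the flags occurring in the two sequences. Adjacent flags have midpoints at distance at most $1$. By \eqref{eq:adjacent} and downward induction, $\phi_i$ is adjacent to $\phi'_i$ for every $i$.

If $v(\phi_i)\neq v(\phi'_i)$, then adjacency forces $m(\phi_i)=m(\phi_i')$, and so $\phi_h=\phi'_h$ for all $h<i$. Consequently $v(\phi_i)\neq v(\phi'_i)$ for at most one $i$. The two sequences thus differ only in that flags are replaced by adjacent flags, and that either one stage or the initial geodesic has its final point moved a distance $1$. The result now follows from Lemma~\ref{lem:chains}.
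\end{proof}

Let $Z(u_0)=T$. For any other vertex $v$ of $\mathcal T$, let $Z(v)=Z_\eps$, where $\eps$ is the last edge of $[u_0,v]$. We define the \emph{normal form} $\Gamma(z)$ of an $M$-point $z\in Z(v)$. If $v=u_0$, it lists the $N$-points of $[o,z]$. Otherwise, let $c$ be the extended chain to $z$ from the last checkpoint on $[u_0,v]$, let $y$ be the first term of $c$, and set
\[\Gamma(z)=\gamma\big(\flag(y)\big),\ c .\]

\begin{lem}\label{lem:fellow}
For each $a\in G$ there is $C$ such that $\Gamma(go)$ and $\Gamma(gao)$ are $C$-close for all $g\in G$.
\end{lem}

\begin{proof}
We examine two kinds of move.

Suppose first that $z,z'\in Z(v)$ are $M$-points within distance $R$. If $v=u_0$, their normal forms are close geodesics of $T$. Otherwise their extended chains are close by Lemma~\ref{lem:chains}, and the first terms $y,y'$ of these chains are within $L^{2k}R$. So $\flag(y)$ and $\flag(y')$ are joined by a bounded number of adjacencies. By Lemma~\ref{lem:gray}, the sequences $\Gamma(z)$ and $\Gamma(z')$ are close, with a constant that depends only on $R$.

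Suppose next that $\eps$ is an edge from $v$ to $v'$ pointing away from $u_0$. A vertex $y\in Y_\eps$ gives $M$-points $z\in Z(v)$ and $z'\in Z(v')$. If $\eps$ is not a checkpoint, or if $v=u_0$, then $\Gamma(z')$ is obtained from $\Gamma(z)$ by appending at most three terms. Otherwise, we must also replace the initial part $\gamma(\flag(\Pi y))$ by $\gamma(\flag(\Pi m))$, where $m$ is the midpoint belonging to $\flag(y)$. By \eqref{eq:adjacent} and Lemma~\ref{lem:gray}, the sequences $\Gamma(z)$ and $\Gamma(z')$ are uniformly close.

Now choose a vertex of $Y_\eps$ for both orientations of each edge $\eps$ of $[u_0,au_0]$. The $g$-translates of these vertices let us pass from $go$ to $gao$ by a bounded number of moves of the two kinds. Up to translation, only finitely many pairs $z,z'$ arise in the moves of the first kind, and so $R$ is bounded independently of $g$.
\end{proof}

\begin{lem}\label{lem:regular}
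The $G$-translates of the sequences $\Gamma(go)$, for $g\in G$, form a regular family.
\end{lem}

\begin{proof}
Segments are recognized by local conditions. A nontrivial segment in $T$ is a geodesic whose first step leaves $Y_\eps$. In $T_1\times T_2$ it is a geodesic in the coordinate transverse to $Y_\eps$. In $T_1\times T_1$ it is, up to translation, a pair of geodesics of equal length that leave one point in different directions. Being a geodesic in a tree just means not backtracking. The condition that the edge path be reduced is local as well: if $\eps_{i+1}$ is the reverse of $\eps_i$, then $\sigma_i$ has only one term. A finite automaton can also count mixed turns up to $2k$. So the stages form a regular family, as do the extended chains with fewer than $2k$ mixed turns.

Call a sequence $\phi^-,p,\phi$ a \emph{block} if $p$ is a stage ending at $v(\phi)$ and $\phi^-=\flag(\Pi\, m(\phi))$, where $\Pi$ is the composite along the edge path of $p$. The point $\Pi\, m(\phi)$ is the first term of the stage $q$ over the same edge path that ends at $m(\phi)$. By Lemma~\ref{lem:chains}, the stages $p$ and $q$ are $C$-close for a uniform $C$. Conversely, let $q$ be any stage that ends at $m(\phi)$ and starts in the same tree $Y_{\eps^-}$ as $p$. Since $\mathcal T$ is a tree, $q$ has the same edge path as $p$, and so it starts at $\Pi\, m(\phi)$.

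The blocks are therefore recognized by a nondeterministic automaton that reads $p$ while guessing a $C$-close stage $q$. It stores the orbit of the pair formed by the current terms of $p$ and $q$, for which there are finitely many possibilities. It uses this to check that $q$ starts in the same tree as $p$, at a point $y$ with $\flag(y)=\phi^-$, and that $q$ ends at $m(\phi)$.

Finally, a sequence in our family is either a geodesic between translates of $o$ in one copy of $T$, or is assembled from the following pieces, overlapping in their flags:
\begin{enumerate}
\item a geodesic in the tree at an $F$-vertex $u$, from a translate of $o$ to $v(\phi)$, followed by $\phi$, where $\phi$ is a flag at an edge leaving $u$;
\item any number of blocks;
\item $\flag(y)$, followed by an extended chain with fewer than $2k$ mixed turns, from $y$ to a translate of $o$.
\end{enumerate}
Every sequence assembled in this way lies in the family, because consecutive pieces share an oriented edge and so the whole edge path is reduced. Each kind of piece forms a regular family, and the lemma follows.
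\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:automatic}]
Let $\mathcal L$ be the regular language given by Lemma~\ref{lem:regular}. Its letters are orbits of pairs $(\omega,\omega')$, and we evaluate such a letter as $\pos(\omega)^{-1}\pos(\omega')\in G$. The prefixes of the word of $\Gamma(go)$ then represent the images of its terms under $\pos$, and the whole word represents $g$. Thus $\mathcal L$ maps bijectively onto $G$, and its letters and their inverses form a finite generating set. Applying Lemma~\ref{lem:fellow} to each generator gives the fellow traveller property.
\end{proof}

\section{Twisted conjugacy and counter machines}\label{sec:machine}

Given $\alpha,\beta:E\to F$ and $w,w'\in F$, we write $w\sim w'$ if $\alpha(x)w'=w\beta(x)$ for some $x\in E$. In this section we prove:

\begin{thm}\label{thm:twisted}
There is a balanced pair $\alpha,\beta:E_0\to F_0$, and there are computable sequences $g_n,g'_n\in F_0$, such that $\{n: g_n\sim g_n'\}$ is not recursive.
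\end{thm}

The use of reversible machines to obtain undecidability for injective morphisms is due to Lecerf, as is the device of running a computation backwards once it halts \cite{Lecerf}. The encoding of counters by prime powers is due to Minsky \cite{Minsky}.

A \emph{counter machine} has finitely many states, finitely many counters with values in $\N$, and finitely many instructions, each leading from one state to another. An instruction either does nothing, increments a counter, decrements a positive counter, tests that a counter is zero, or tests that a counter is positive. The machine is \emph{deterministic} if any two instructions with the same source are the two tests of one counter. It is \emph{reversible} if the same holds for instructions with the same target. Morita showed that each deterministic counter machine is simulated by a deterministic reversible one \cite{Morita}. Together with the universality of counter machines \cite{Minsky}, this gives:

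\begin{prop}\label{prop:morita}
There is a deterministic reversible counter machine with states $q_0\neq q_1$, such that the set of $n$ for which the computation from $(q_0;n,0,\ldots,0)$ reaches $q_1$ is not recursive.
\end{prop}

\begin{defn}
A \emph{network} is a finite directed graph without loops or multiple edges, whose vertices and edges are called \emph{nodes} and \emph{wires}, with the following data. Each node $v$ has positive integers $d_v,e_v$ with $\frac45\leq e_v/d_v\leq\frac54$. Each wire $f$ has integers $b_f,c_f$. The wires leaving $v$ have distinct values of $b_f$ modulo $d_v$, and the wires entering $v$ have distinct values of $c_f$ modulo $e_v$.

A \emph{configuration} is a pair $(f,m)$, where $f$ is a wire and $m\in\Z$. Whenever $f$ enters $v$ and $f'$ leaves $v$, there are \emph{moves}
\[(f,\ d_vk+b_{f'})\longrightarrow(f',\ e_vk+c_f)\qquad(k\in\Z).\]
Two configurations are \emph{connected} if a finite sequence of moves takes one of them to the other.
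\end{defn}

\begin{lem}\label{lem:network}
There is a connected network with wires $f_*,f_*'$, such that the set of $n$ for which $(f_*,2^n)$ and $(f'_*,2^n)$ are connected is not recursive.
\end{lem}

\begin{proof}
Start with the machine of Proposition~\ref{prop:morita}, and delete all instructions leaving $q_1$. Adjoin a copy $\bar q$ of each state, with $\bar q_1=q_1$. For each instruction from $q$ to $q'$, adjoin the inverse instruction from $\bar q'$ to $\bar q$. The new machine is deterministic and reversible. It takes $(q_0;n,0,\ldots,0)$ to $(\bar q_0;n,0,\ldots,0)$ exactly when the original computation reaches $q_1$, and it never passes from $\bar q_0$ to $q_0$.

Encode the counters $(n_1,n_2,\ldots)$ by the integer $2^{n_1}3^{n_2}\cdots$. An instruction from $q$ to $q'$ on the counter with prime $p$ then becomes a finite set of \emph{rules}
\[(q,\ D_qk+b)\longmapsto(q',\ D'_{q'}k+c)\qquad(k\in\Z).\]
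For an increment take $(D_q,D'_{q'})=(4,4p)$, with $0\leq b<4$ and $c=pb$. For a decrement take the inverse rules. For a test take $D_q=D'_{q'}=4p$, where $b=c\in[0,4p)$ ranges over the multiples of $p$ if the test is for a positive counter, and over the other residues if it is for zero. To do nothing take $D_q=D'_{q'}=4$ and $0\leq b=c<4$. Any modulus left undefined is set to $4$. By determinism, $D_q$ is well defined and the rules leaving $q$ have distinct values of $b$ modulo $D_q$. By reversibility, the same holds for $D'_{q'}$ and $c$.

For each state $q$ take a node $q^{\rm in}$ with $d=e=D'_q$, a node $q^{\rm out}$ with $d=e=D_q$, and a wire $f_q$ from $q^{\rm in}$ to $q^{\rm out}$. For each rule take a directed path from $q^{\rm out}$ to $(q')^{\rm in}$ through $l\geq1$ new nodes. Give these nodes the values $(d,e)=(i_0,i_1),\ldots,(i_{l-1},i_l)$, where $i_0=D_q$ and $i_l=D'_{q'}$, all terms are at least $4$, and consecutive terms differ by at most $1$. The first wire of this path has $b_f=b$, and its last wire has $c_f=c$. All other values of $b_f$ and $c_f$ are zero.

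The moves take $(f_q,D_qk+b)$ along the path of the relevant rule, through the values $i_0k,\ldots,i_lk$, to $(f_{q'},D'_{q'}k+c)$. At most one move applies to each configuration, so the network simulates the machine. Let $f_*=f_{q_0}$ and $f'_*=f_{\bar q_0}$. Some computation reaches $q_1$, so these wires lie in one component, and we discard the other components.
\end{proof}

Let $\Theta$ be the graph obtained from this network by adding a loop $x_v$ at each node $v$. Let $F_0$ be free on a letter $a$ and on one \emph{marker} $\mu_v$ for each node. We assign elements $\alpha(\sigma),\beta(\sigma)\in F_0$ to each edge path $\sigma$ of $\Theta$ by setting
\[\alpha(x_v)=a^{d_v},\qquad \beta(x_v)=a^{e_v},\qquad \alpha(f)=a^{b_f}\mu_v,\qquad \beta(f)=\mu_{v'}a^{c_f},\]
where $f$ is a wire from $v$ to $v'$. Choosing a base node, we obtain homomorphisms $\alpha,\beta:E_0\to F_0$, where $E_0=\pi_1\Theta$.

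\begin{lem}\label{lem:immersion}
If $\sigma$ is a reduced path in $\Theta$, then no marker cancels when $\alpha(\sigma)$ or $\beta(\sigma)$ is freely reduced. Moreover, $\alpha$ and $\beta$ are injective and form a balanced pair.
\end{lem}

\begin{proof}
Build a labelled graph $\Theta_\alpha$ as follows. For each node $v$ take a circle of $a$-edges with vertex set $\Z/d_v$. For each wire $f$ from $v$ to $v'$, add a $\mu_v$-edge from vertex $b_f$ of the circle of $v$ to vertex $0$ of the circle of $v'$. Build $\Theta_\beta$ from circles with vertex sets $\Z/e_v$, by adding a $\mu_{v'}$-edge from vertex $0$ of the circle of $v$ to vertex $-c_f$ of the circle of $v'$. Each graph is obtained from $\Theta$ by subdividing the loops and sliding ends of wires along them. This gives homotopy equivalences from $\Theta$, under which a path $\sigma$ acquires the label $\alpha(\sigma)$ or $\beta(\sigma)$.

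Both graphs immerse in the rose of $F_0$, by the conditions on residues and the absence of multiple wires. So $\alpha$ and $\beta$ are injective. When the image of a reduced path $\sigma$ is tightened in either graph, no marker edge is lost, and the tightened path reads a reduced word. This proves the first claim.

Let $T$ be the Cayley tree of $F_0$, with each marker edge subdivided into $S$ edges. The universal covers of $\Theta_\alpha$ and $\Theta_\beta$ are subtrees $T_1,T_2\subseteq T$. The homotopy equivalence $\Theta_\alpha\to\Theta_\beta$ can be chosen to be linear on each circle, where it stretches by $e_v/d_v\leq\frac54$. It then sends each marker edge to a path made of the corresponding marker edge and two paths in circles, and the lengths of those two paths do not depend on $S$. For large $S$ it is therefore $\frac54$-Lipschitz. The same applies to a homotopy inverse, and we lift both maps.
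\end{proof}

For a configuration $(f,m)$, where $f$ enters $v$, let $w(f,m)=a^m\mu_va^{c_f}$.

\begin{lem}\label{lem:simulation}
Let $f$ and $f'$ enter $v$ and $v'$. Then $(f,m)$ and $(f',m')$ are connected if and only if there is a path $\sigma$ in $\Theta$ from $v$ to $v'$ with
\begin{equation}\label{eq:twisted}
\alpha(\sigma)\,w(f',m')=w(f,m)\,\beta(\sigma).
\end{equation}
\end{lem}

\begin{proof}
Suppose that $\sigma$ is reduced and satisfies \eqref{eq:twisted}, and that it crosses $n\geq1$ wires, with signs $\eta_1,\ldots,\eta_n$. By Lemma~\ref{lem:immersion}, the markers in the reduced form of the left side have signs $(\eta_1,\ldots,\eta_n,+)$ or $(\eta_1,\ldots,\eta_{n-1})$. On the right side they have signs $(+,\eta_1,\ldots,\eta_n)$ or $(\eta_2,\ldots,\eta_n)$. Comparing these lists shows that all the $\eta_i$ are equal. Reversing $\sigma$ interchanges the two configurations, so it suffices to consider paths of the form
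\[\sigma=x_{v_0}^{k_0}f_1x_{v_1}^{k_1}\cdots f_nx_{v_n}^{k_n}\qquad(n\geq0),\]
where $f_i$ is a wire from $v_{i-1}$ to $v_i$. Put $f_0=f$.

For such a path, both sides of \eqref{eq:twisted} have the markers $\mu_{v_0},\ldots,\mu_{v_n}$. Their successive exponents of $a$ are
\[
\begin{array}{ccccc}
d_{v_0}k_0+b_{f_1},& d_{v_1}k_1+b_{f_2},&\ldots,& d_{v_n}k_n+m',& c_{f'}\\[2pt]
m,& e_{v_0}k_0+c_{f_0},&\ldots,& e_{v_{n-1}}k_{n-1}+c_{f_{n-1}},& e_{v_n}k_n+c_{f_n}.
\end{array}
\]
As $f'$ and $f_n$ both enter $v_n$, the last entries agree exactly when $f'=f_n$ and $k_n=0$. Agreement of the other entries then says precisely that moves through $f_1,\ldots,f_n$, with parameters $k_0,\ldots,k_{n-1}$, take $(f,m)$ to $(f',m')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twisted}]
Let $\tau$ and $\tau'$ be paths in $\Theta$ from the base node to the terminal nodes of $f_*$ and $f_*'$, and put
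\[g_n=\alpha(\tau)\,w(f_*,2^n)\,\beta(\tau)^{-1},\qquad g'_n=\alpha(\tau')\,w(f'_*,2^n)\,\beta(\tau')^{-1}.\]
The equation $\alpha(x)g_n'=g_n\beta(x)$ is then \eqref{eq:twisted} for the path $\sigma=\tau^{-1}x\tau'$. The theorem follows from Lemmas~\ref{lem:network}, \ref{lem:immersion} and~\ref{lem:simulation}.
\end{proof}

\section{Linked subgroups}\label{sec:linked}

Let $G=G(\alpha,\beta)$, and let $P$, $\Delta$, $\mathcal T$ and $u_0$ be as in Section~\ref{sec:automatic}. For $w\in F$, consider the equalizer
\[\Eq(w)=\{x\in E:\alpha(x)w=w\beta(x)\}\leqslant E.\]
We will detect these subgroups using a notion that makes sense in any group.

\begin{defn}
A finitely generated nonabelian free subgroup $J\leqslant G$ is \emph{linked} if there are $h,z\in G$ with $z\neq1$, such that $J$ commutes elementwise with $hJh^{-1}$, and $z$ commutes with $y\cdot hyh^{-1}$ for every $y\in J$.
\end{defn}

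\begin{prop}\label{prop:linked}
A subgroup of $G$ is linked if and only if it is conjugate to $\alpha(K)$, for some $w\in F$ and some finitely generated nonabelian $K\leqslant\Eq(w)$.
\end{prop}

We first show that passing from $F$ to $G$ creates no new conjugacies.

\begin{lem}\label{lem:fusion}
Let $1\neq U\leqslant F$, and let $c\in G$ satisfy $cUc^{-1}\leqslant F$. Then conjugation by $c$ agrees on $U$ with conjugation by an element of $F$.
\end{lem}

\begin{proof}
The group $U$ fixes the geodesic $[u_0,c^{-1}u_0]$, and we induct on its length. If the length is zero then $c\in F$. Otherwise the first edge ends at a $P$-vertex $v$, and its stabilizer is one of the two direct factors of $G_v\cong E\times E$. This factor has trivial intersection with the other factor, and with each $G_v$-conjugate of the diagonal. Since $U\neq1$, the second edge must have the same type as the first.

The other factor of $G_v$ acts transitively on the edges of this type at $v$. So it contains an element $b$ for which $bu_0$ is the third vertex of the geodesic. As $b$ centralizes $U$, we may replace $c$ by $cb$, and this shortens the geodesic by two edges.
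\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linked}]
Let $K\leqslant\Eq(w)$ be finitely generated and nonabelian. The element $h=s^{-1}w^{-1}$ conjugates $(x,1)$ to $(1,x)$ for all $x\in K$. So $\alpha(K)=K\times1$ is linked, with $z=t$.

Conversely, let $J$ be linked through $h$ and $z$, and let $J'=hJh^{-1}$. Suppose that some $y\in J$ acts hyperbolically on $\mathcal T$. Then $J'$ acts by translations on the axis of $y$. This line is therefore the axis of $hyh^{-1}$, and so $J$ also acts on it by translations. The commutator subgroups of $J$ and $J'$ are now commuting nonabelian subgroups of an edge group. This is impossible, as the edge groups are free.

Thus every element of $J$ is elliptic. Being finitely generated, $J$ fixes a vertex, and so does $J'$. Since they commute, they fix a common vertex, which cannot be an $F$-vertex. After conjugating, we have $J,J'\leqslant E\times E$.

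Nonabelian subgroups of $E$ have trivial centralizer. If $J$ has nonabelian image in one factor, then $J'$ lies in the other factor, and so $J$ lies in the first. Interchanging $J$ and $J'$ if necessary, we may write $J=K\times1$. Then $h(x,1)h^{-1}=(1,\theta(x))$ for a monomorphism $\theta:K\to E$.

The subgroup $D=\{(x,\theta(x)):x\in K\}$ is centralized by $z$, but has trivial centralizer in $P$. Hence $z$ moves the vertex $v$ corresponding to $P$. As $D$ fixes $[v,zv]$, it fixes an edge at $v$. It lies in neither factor, so it lies in a $P$-conjugate of $\Delta$. Thus $\theta$ is the restriction of an inner automorphism of $E$. It follows that a single element of $G$ conjugates $\alpha(x)$ to $\beta(x)$ for all $x\in K$. By Lemma~\ref{lem:fusion}, this element can be chosen in $F$, and so $K\leqslant\Eq(w)$ for some $w\in F$.
\end{proof}

\section{The isomorphism problem is unsolvable}\label{sec:main}

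Let $\alpha,\beta:E_0\to F_0$ be the pair given by Theorem~\ref{thm:twisted}. The relation $\sim$ will always refer to this pair. Let $A$ and $B$ be free groups of rank $r=\rank(E_0)+1$, and put
\[E=E_0*A*B,\qquad F=F_0*A*B.\]
Extend $\alpha$ to $E$ by the identity on $A*B$. Given $g,g'\in F_0$, extend $\beta$ to $\beta_{g,g'}:E\to F$ by
\[\beta_{g,g'}(y)=g^{-1}yg\quad(y\in A),\qquad \beta_{g,g'}(y)=(g')^{-1}yg'\quad(y\in B).\]
Both extensions are injective. Indeed, $\beta_{g,g'}$ is $\beta*\mathrm{id}$ followed by an automorphism of $F$. Let $G(g,g')=G(\alpha,\beta_{g,g'})$.

We use the following trees in the next two lemmas, where we write $\beta$ for $\beta_{g,g'}$. Let $y$ range over the union of a basis of $A$ and a basis of $B$. Put $g_y=g$ if $y\in A$, and $g_y=g'$ if $y\in B$. Let $\mathcal S_E$ be the tree with vertex set $E/E_0$, and with an edge $(x,y)$ from $xE_0$ to $xyE_0$ for each $x\in E$ and each $y$. This is an \emph{$A$-edge} or a \emph{$B$-edge} according to $y$, and its stabilizer is trivial. Define $\mathcal S_F$ in the same way. For $w\in F$, there are maps $\iota,\iota_w:\mathcal S_E\to\mathcal S_F$ given by
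\begin{align*}
\iota(xE_0)&=\alpha(x)F_0, & \iota(x,y)&=(\alpha(x),\,y),\\
\iota_w(xE_0)&=w\beta(x)F_0, & \iota_w(x,y)&=(w\beta(x)g_y^{-1},\,y).
\end{align*}
These maps of trees are injective on edges, and hence are isometric embeddings.

\begin{lem}\label{lem:stillbalanced}
The pair $(\alpha,\beta_{g,g'})$ is balanced.
\end{lem}

\begin{proof}
Let $T^0_1,T^0_2\subseteq T^0$ be trees as in the proof of Lemma~\ref{lem:immersion}, with their $\frac54$-Lipschitz maps, and let $o\in T^0$ be a vertex. Enlarge the two subtrees, keeping them $E_0$-cocompact, so that $o\in T_1^0$ and $g_y^{-1}o\in T_2^0$ for all $y$. The maps extend by precomposing with nearest point projections.

Attach a loop of length $S$ to $F_0\backslash T^0$ at the image of $o$, for each $y$, and let $T$ be the universal cover. Let $T_1$ be the union of the $\alpha(E)$-translates of $T_1^0$ and of the arcs $[o,yo]$. Let $T_2$ be the union of the $\beta(E)$-translates of $T^0_2$ and of the arcs $g_y^{-1}[o,yo]$. Since $\iota$ and $\iota_1$ are embeddings, each $T_i$ is a subtree made of disjoint copies of $T^0_i$ indexed by the vertices of $\mathcal S_E$, joined by arcs of length $S$ indexed by the edges of $\mathcal S_E$.

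Extend the two maps equivariantly over these copies, and linearly over the arcs. Each arc is sent to a path of length at most $S+C$, where $C$ does not depend on $S$. For large $S$ the extended maps are $\frac54$-Lipschitz.
\end{proof}

\begin{lem}\label{lem:equalizer}
Let $K\leqslant\Eq(w)$ be nonabelian, where $w\in F$. If $K$ has nontrivial image under both of the retractions $E\to A$ and $E\to B$, then $g\sim g'$.
\end{lem}

\begin{proof}
The embeddings $\iota$ and $\iota_w$ are both equivariant with respect to $\alpha|_K$. We claim that they agree on the axis of each hyperbolic element $x\in K$. Both send this axis onto the axis of $\alpha(x)$ and preserve its direction, so there they differ by a translation. Choose $x'\in K$ that does not commute with $x$. As $E$ is free, $x'x(x')^{-1}$ does not commute with $x$. As edge stabilizers are trivial, the axes of these two elements do not share a ray. So the axis of $x'x(x')^{-1}$ has bounded projection to the axis of $x$. The two embeddings send this projection to the same set, and the translation is therefore trivial.

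By hypothesis, one such axis contains an $A$-edge and one contains a $B$-edge. The embeddings agree on these edges, and hence on the geodesic between them. It follows that they agree on an $A$-edge and a $B$-edge with a common vertex.

Agreement on the edge $(x,y)$ means that $\alpha(x)^{-1}w\beta(x)=g_y$. In that case $\alpha(xy)^{-1}w\beta(xy)=g_y$ as well. The common vertex is thus a coset of $E_0$ containing elements $x_1,x_2$ with
\[\alpha(x_1)^{-1}w\beta(x_1)=g,\qquad\alpha(x_2)^{-1}w\beta(x_2)=g'.\]
The element $x=x_1^{-1}x_2\in E_0$ satisfies $\alpha(x)g'=g\beta(x)$.
\end{proof}

\begin{prop}\label{prop:iso}
Let $g,g'\in F_0$. Then $G(g,g')\cong G(g,g)$ if and only if $g\sim g'$.
\end{prop}

\begin{proof}
Suppose that $\alpha(x)g'=g\beta(x)$ with $x\in E_0$. Let $\theta$ be the automorphism of $E$ that fixes $E_0*A$ and sends $y\in B$ to $x^{-1}yx$. Let $\psi$ be the automorphism of $F$ that fixes $F_0*A$ and sends $y\in B$ to $\alpha(x)^{-1}y\alpha(x)$. Then $\psi\alpha=\alpha\theta$. We also have $\psi\beta_{g,g'}=\beta_{g,g}\theta$, since these maps agree on $E_0*A$, and they conjugate $B$ by $\alpha(x)g'$ and by $g\beta(x)$ respectively. So there is an isomorphism $G(g,g')\to G(g,g)$ that is $\psi$ on $F$, is $\theta\times\theta$ on $E\times E$, and fixes $s$ and $t$.

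For the converse, let $\lambda(G)$ be the largest dimension of the span of a linked subgroup in $H_1(G;\Q)$. This is an isomorphism invariant.

In $G(g,g)$ we have $A*B\leqslant\Eq(g)$, so $\alpha(A*B)$ is linked by Proposition~\ref{prop:linked}. Let $\chi:F\to\Z^{2r}$ kill $F_0$ and abelianize $A*B$. Then $\chi$ extends to $G(g,g)$, by sending $(x,x')$ to $\chi\alpha(x)+\chi\beta_{g,g}(x')$ and killing $s$ and $t$. Hence $\lambda(G(g,g))\geq2r$.

Now suppose that $g\not\sim g'$. By Proposition~\ref{prop:linked} and Lemma~\ref{lem:equalizer}, each linked subgroup of $G(g,g')$ is conjugate to some $\alpha(K)$, where $K$ has trivial image in $A$ or in $B$. The span of $K$ in $H_1(E;\Q)$ then has dimension at most $\rank(E_0)+r$. Therefore $\lambda(G(g,g'))\leq 2r-1$, and the two groups are not isomorphic.
\end{proof}

\begin{thm}\label{thm:main}
There is an algorithm that takes $n\in\N$ and returns finite presentations of automatic groups $G_n$ and $G_n'$, such that $\{n : G_n\cong G_n'\}$ is not recursive. Each of these groups is the fundamental group of a finite aspherical $2$-complex.
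\end{thm}

\begin{proof}
Let $g_n$ and $g_n'$ be as in Theorem~\ref{thm:twisted}, and let $G_n=G(g_n,g_n)$ and $G_n'=G(g_n,g'_n)$. Their defining relations need only be imposed on a basis of $E$, so finite presentations can be computed from $n$. The groups are automatic by Lemma~\ref{lem:stillbalanced} and Theorem~\ref{thm:automatic}. By Proposition~\ref{prop:iso}, we have $G_n\cong G'_n$ exactly when $g_n\sim g_n'$, and this condition is not recursive.

Finally, each group is the fundamental group of a finite graph of spaces with $\pi_1$-injective attaching maps. Its edge spaces are roses, and its vertex spaces are a rose and a product of two roses. The total space is a finite aspherical $2$-complex.
\end{proof}

\begin{thebibliography}{ECH+92}

\bibitem[BGSS91]{BGSS}
G.~Baumslag, S.~M. Gersten, M.~Shapiro, and H.~Short.
\newblock Automatic groups and amalgams.
\newblock {\em J. Pure Appl. Algebra}, 76:229--316, 1991.

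\bibitem[Bri03]{Bridson}
M.~R. Bridson.
\newblock The conjugacy and isomorphism problems for combable groups.
\newblock {\em Math. Ann.}, 327:305--314, 2003.

\bibitem[DG08]{DahmaniGroves}
F.~Dahmani and D.~Groves.
\newblock The isomorphism problem for toral relatively hyperbolic groups.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 107:211--290, 2008.

\bibitem[DG11]{DahmaniGuirardel}
F.~Dahmani and V.~Guirardel.
\newblock The isomorphism problem for all hyperbolic groups.
\newblock {\em Geom. Funct. Anal.}, 21:223--300, 2011.

\bibitem[ECH+92]{Epstein}
D.~B.~A. Epstein, J.~W. Cannon, D.~F. Holt, S.~V.~F. Levy, M.~S. Paterson, and W.~P. Thurston.
\newblock {\em Word processing in groups}.
\newblock Jones and Bartlett, Boston, 1992.

\bibitem[HHRS]{HHRS}
S.~Hermiller, D.~F. Holt, S.~Rees, and T.~Susse.
\newblock Automaticity for graphs of groups.
\newblock arXiv preprint, 2019.

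\bibitem[Lec63]{Lecerf}
Y.~Lecerf.
\newblock Machines de {T}uring r\'eversibles.
\newblock {\em C. R. Acad. Sci. Paris}, 257:2597--2600, 1963.

\bibitem[Min67]{Minsky}
M.~L. Minsky.
\newblock {\em Computation: finite and infinite machines}.
\newblock Prentice-Hall, 1967.

\bibitem[Mor96]{Morita}
K.~Morita.
\newblock Universality of a reversible two-counter machine.
\newblock {\em Theoret. Comput. Sci.}, 168:303--320, 1996.

\bibitem[OS22]{OlshanskiiSapir}
A.~Yu. Olshanskii and M.~V. Sapir.
\newblock Algorithmic problems in groups with quadratic {D}ehn function.
\newblock {\em Groups Geom. Dyn.}, 16, 2022.

\bibitem[Ree22]{Rees}
S.~Rees.
\newblock The development of the theory of automatic groups.
\newblock In {\em In the tradition of Thurston II}. Springer, 2022.

\bibitem[Sel95]{Sela}
Z.~Sela.
\newblock The isomorphism problem for hyperbolic groups. {I}.
\newblock {\em Ann. of Math.}, 141:217--283, 1995.

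\end{thebibliography}

\end{document}
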